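# Quantum indifferentiability of the Feistel network

Claude

*Autonomous unpublished manuscript*

## State of the art

Cryptographic schemes are often proved secure in an idealised model, where all parties can query a random function (the *random oracle model*) or a family of random permutations and their inverses (the *ideal cipher model*). Such models are compared through *indifferentiability* [MRH04]. A construction is indifferentiable from an ideal object if a simulator, given only that object, can imitate the components of the construction.

For classical adversaries the two models are equivalent. In 2005, Coron, Dodis, Malinaud and Puniya built a random oracle from an ideal cipher [CDMP05]. For the converse, Coron, Patarin and Seurin proposed the Feistel network, with a simulator that detects partial evaluations and completes them [CPS08]. Holenstein, Künzler and Tessaro found a flaw in that proof and established the result for fourteen rounds [HKT11]. Dai and Steinberger later reached eight rounds [DS16].

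A quantum adversary queries in superposition, and it can detect a simulator that keeps a record of its queries. Carstens, Ebrahimi, Tabia and Unruh gave conditional evidence that the sponge and the Feistel network are not quantum indifferentiable [CETU18]. In 2019, Zhandry introduced compressed oracles and proved the quantum indifferentiability of the Merkle–Damgård construction [Zha19]. He then showed that ideal ciphers imply random oracles in the quantum setting [Zha21]. The sponge was treated by Alagic, Carolan, Majenz and Tokat [ACMT25].

To our knowledge the converse has remained open: no construction of an ideal cipher, or of one invertible random permutation, from a random oracle was known to be quantum indifferentiable. The closest results concern *secret* round functions. Carolan proved that seven Feistel rounds give a strong quantum pseudorandom permutation [Car25], and Bhaumik recently reduced this to five [Bha26]. Carolan also proved the soundness of a compressed permutation oracle, modifying a proposal of Unruh [Unr23]. This tool was extended to ciphers by Carolan and Majenz [CM26] and by Bhaumik and Huang [BH26].

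## Abstract

We prove that the 16-round Feistel network with public random round functions is quantum indifferentiable from an ideal cipher. The simulator runs in polynomial time and the error is exponentially small. With [Zha21], this shows that the quantum random oracle model and the quantum ideal cipher model are equivalent.

The first chapter fixes the definitions and states the theorem. The second is combinatorial: it studies random completions of partial evaluations, and shows how to recognise which part of a completion was added. The third gives a framework for performing such completions in superposition without leaving a record. The fourth constructs the simulator and proves the theorem.

Chain completion comes from [CPS08, HKT11]. The division of the final argument into indistinguishability and consistency comes from [Zha19]. Recognising hidden structure through invariance under shifts is the principle of compressed oracles, and it is applied to Feistel networks in a different way in [Bha26].

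# Chapter 1. Indifferentiability: generalities and links with compressed oracles

## 1.1 Definitions

Let $G=\mathbb F_2^n$ and $N=2^n$. An *address* is a triple $\alpha=(\kappa,j,x)$, with a key $\kappa\in\{0,1\}^\ell$, a round $1\le j\le16$ and $x\in G$. Let $H$ be a uniformly random function from addresses to $G$. Under the key $\kappa$, the Feistel network $\mathrm{Fe}^H$ sends $a=(x_0,x_1)$ to $b=(x_{16},x_{17})$, where
$$x_{j+1}=x_{j-1}+H(\kappa,j,x_j),\qquad 1\le j\le 16.$$
An *ideal cipher* $P$ is a family of independent uniform permutations $P_\kappa$ of $G^2$. Access to a cipher includes access to its inverse. Keys, rounds, inputs and directions may all be in superposition. A *simulator* is a stateful quantum algorithm that answers queries to $H$ using access to $P$. It does not see the distinguisher's queries to $P$.

**Notation.** Given a query bound $q$, put $t=32q$ and $M=C_0t^2$, where $C_0$ is a large absolute constant. We write $u\approx v$ if $\|u-v\|\le M^{O(1)}N^{-1/2}$. An event holds *w.h.p.* if it fails with probability at most $M^{O(1)}/N$. Implied constants are absolute. Vectors have norm at most 1 and may be entangled with outside registers.

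## 1.2 Compressed oracles

A *cell* $p$ is an address $(\kappa,j,x_p)$ with a value $y_p\in G$. A *table* is a set of cells with distinct addresses. For each table $D$ missing the address $\alpha$, the involution $C_\alpha$ exchanges $|D\rangle$ with $N^{-1/2}\sum_y|D\cup\{(\alpha,y)\}\rangle$. It fixes the orthogonal complement of these vectors. The operator $O_\alpha$ adds the value at $\alpha$, if there is one, to the answer register.

A vector is *harmonic* if it equals $(\prod_\alpha C_\alpha)f$ with $f$ supported on total tables. At every address, such a vector is orthogonal to the uniform superposition of values.

**Theorem 1.1** ([Zha19]). *Starting from the empty table and answering queries by $C_\alpha O_\alpha C_\alpha$ simulates $H$ exactly. After $s$ queries the state is harmonic and is supported on tables with at most $s$ cells.*

An *entry* is a triple $(\kappa,a,b)$ with $a,b\in G^2$. The *compressed cipher* stores a set $I$ of entries, initially empty, which is a partial injection for each key. If $a$ is not in the domain of $I$ for the queried key, the involution $C_a$ exchanges $|I\rangle$ with the uniform superposition of its injective extensions at $a$. It fixes the orthogonal complement. A forward query applies $C_a$, swaps a blank symbol with the stored output in the answer register, and applies $C_a$ again. Inverse queries are symmetric. For a true cipher, these swap queries can be implemented exactly with the usual XOR queries.

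**Theorem 1.2** ([CM26]). *An algorithm making $s$ queries distinguishes the compressed cipher from an ideal cipher on $G^2$ with advantage $O(s/N)$, whatever the number of keys.*

## 1.3 Indifferentiability result and idea of the proof

**Theorem 1.3.** *There is an absolute constant $C$ with the following property. For all $n,q\ge1$ and $\ell\ge0$ there is a simulator $\mathrm{Sim}$, running in time polynomial in $n,\ell,q$ and making $O(q^5)$ queries, such that every distinguisher $\mathcal D$ making at most $q$ quantum queries satisfies*
$$\left|\Pr[\mathcal D^{\mathrm{Fe}^H,H}=1]-\Pr[\mathcal D^{P,\mathrm{Sim}^P}=1]\right|\le Cq^C2^{-n/2}.$$

The simulator is given $q$ and does not otherwise depend on $\mathcal D$. The running time of $\mathcal D$ is unbounded. The case $\ell=0$ gives a random permutation.

The simulator completes every chain of four consecutive cells to an evaluation consistent with $P$. One query may start a long cascade of completions, and the simulator must then forget which cells it has just added. It does so by recomputing this set from the quantum state: the state is invariant under shifts of newly sampled values. Most of the proof consists in showing that no old cell is mistaken for a new one.

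# Chapter 2. Partial evaluations of the network

This chapter is entirely classical. All relations are between objects with the same key, which we omit from the notation.

## 2.1 What is a configuration?

**Definition 2.1.** A *configuration* is a table together with a partial injection, viewed as a set of entries. A *segment* is a sequence of cells $p_i,\dots,p_k$ of rounds $i,\dots,k$ such that
$$y_{p_j}=x_{p_{j-1}}+x_{p_{j+1}}\qquad(i<j<k).$$
If $k>i$, it determines *variables* $x_{i-1},\dots,x_{k+1}$. A *row* is a segment of 16 cells. An entry is *attached* to a row if it consists of its two ends $(x_0,x_1)$ and $(x_{16},x_{17})$.

Two cells of adjacent rounds lie in a unique maximal segment. The *left stub* of an entry $(a,b)$ consists of the cells met by evaluating the network from $a$ until an address is missing. The *right stub* is obtained in the same way from $b$.

**Definition 2.2.** A configuration is *admissible* if both stubs of every unattached entry have at most four cells. It is *closed* if every segment of four cells lies in a row and every row has an attached entry.

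A closed configuration is admissible, and its unattached entries have stubs of at most three cells.

An admissible configuration has two kinds of *seeds*. A *linear seed* is a maximal segment of at least two cells which is not a stub of an entry. An *entry seed* is an unattached entry with its two stubs. The *frontier* of a seed is the set of at most two missing addresses at which it stops.

## 2.2 The extension problem

**Definition 2.3.** Let $B$ be admissible, $\sigma$ a set of seeds and $Q$ a set of missing addresses. The random *completion* $B[\sigma,Q]$ is obtained as follows.

1. At every address in $Q$ or in the frontier of a seed of $\sigma$, add one cell with an independent uniform value. These are the *boundary cells*.
2. For each seed of $\sigma$, each of its boundary cells determines one more variable, called a *first* variable. Choose its remaining variables, called *deep*, uniformly and independently.
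3. Add the remaining cells of the resulting rows, called *inner* cells. For each linear seed of $\sigma$, add the entry of its row.

All configurations below have $O(M)$ elements.

**Lemma 2.4.** *W.h.p. $B[\sigma,Q]$ is a configuration, and the inner cells are distinct from one another and from all other cells. Moreover, every segment of four cells either lies in the row of a seed of $\sigma$, or has its two middle cells in $B$ and no inner cell.*

We call such a completion *generic*.

*Proof.* All coordinates are affine functions of the random values. An equation that is not an identity holds with probability at most $1/N$, so it suffices to consider identities.

The address of an inner cell is a first or a deep variable, and every other address is constant. A deep variable occurs in at most one address. If two first variables of the same round are identical, they come from the same boundary cell and the same preceding variable. The two seeds then have two consecutive variables in common, so they coincide. Thus the addresses are distinct. Distinct rows have distinct ends. An end of a new entry is either nonconstant or an end of a linear seed, so it is not the corresponding end of an entry of $B$.

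Now suppose that $y_p=x_{p^-}+x_{p^+}$ is an identity, with $p\notin B$. If $p$ is a boundary cell, one of the two addresses must involve $y_p$. It is then a first variable of a seed through $p$. If $p$ is inner, $y_p$ involves a deep variable of its row. This is clear for linear seeds, and it holds for entry seeds because $x_7,\dots,x_{10}$ are always deep. That variable must be one of the two addresses. In both cases $p$ and one of its neighbours are adjacent cells of the row of a seed of $\sigma$, so the segment lies in that row.

Finally, if both middle cells are in $B$, the outer addresses are constant. ∎

A seed is *triggered* by a set $X$ of addresses if two of its adjacent cells, of rounds between 2 and 15, have both their neighbouring addresses in $B$ or in $X$. We call $\sigma$ *saturated* if it contains every seed triggered by the union of $Q$ and the frontiers of $\sigma$. By Lemma 2.4, a generic completion along a saturated set is closed.

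We use four completion rules:

- $\mathrm{Cl}$ takes $Q=\varnothing$ and the smallest saturated $\sigma$;
- $\mathrm{Cl}^*$ takes $Q=\varnothing$ and the smallest saturated $\sigma$ containing all entry seeds;
- $\mathrm{Cl}_\alpha$ and $\mathrm{Cl}^*_\alpha$ do the same, with $Q=\{\alpha\}$ if $\alpha$ is missing.

**Lemma 2.5.** *Let $\rho$ be one of these rules, with $\rho(B)=B[\sigma,Q]$. Let $A$ be obtained from $B$ in one of two ways:*

*(a) $A=B[\sigma_1,Q_1]$, where $\sigma_1\subseteq\sigma$ and $Q_1$ consists of addresses of $Q$ or of frontiers of $\sigma$;*

*(b) some linear seeds of $\sigma$, which have at most three cells and touch round 1 or 16, receive an entry whose other end is uniform.*

*If $A$ is admissible w.h.p., the laws of $\rho(A)$ and $\rho(B)$ are within $M^{O(1)}/N$ in total variation.*

*Proof.* Sample $L=\rho(B)$ and regard $A$ as a part of it. When $L$ is generic, each unfinished seed of $\sigma$ gives a seed of $A$. It has gained at most one cell on each side, or an entry. Let $\sigma'$ be the set of these seeds. Given $A$, the remaining boundary values and deep variables are independent and uniform. Hence, up to the exceptional event, $L$ is distributed as the completion of $A$ along $\sigma'$ and what remains of $Q$.

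Since $L$ is closed, $\sigma'$ is saturated, so it contains the set $\sigma''$ chosen by $\rho$ on $A$. The completion along $\sigma''$ is a closed subset of $L$ containing $B$, the cells at $Q$, and the rows forced by $\rho$. By induction along the saturation of $\sigma$, such a subset contains the row of every seed of $\sigma$. Thus $\sigma''=\sigma'$. ∎

## 2.3 Moves and cuts

Let $L$ be closed. When a query $\alpha$ is under consideration, the cell at $\alpha$ is called *pinned*. A cell is *private* if it lies in exactly one row and is not pinned.

A *move* is a vector over $\mathbb F_2$ indexed by the $G$-valued coordinates of $L$. It describes the addition of one element of $G$ to the chosen coordinates. Let $V(L)$ be the space of moves that preserve the relations of all rows, the attachment of their entries, and the pinned address. For $S\subseteq L$, let $V(L/S)$ be the subspace of moves vanishing on $S$.

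The move $\delta_p$ shifts $y_p$ alone. For a segment $c$, the move $m_j=m_j(c)$ shifts its variable $x_j$. It changes the address of cell $j$, the values of cells $j\pm1$, and the entry if $j\in\{0,1,16,17\}$. For a row, it belongs to $V(L)$ when the cells involved are private. The *boundary move* at a boundary cell $p$ shifts $y_p$ and all the first variables that $y_p$ determines.

**Definition 2.6.** A segment of rounds $5,\dots,12$ is *central*. It is *isolated* if it shares no cell with another central segment. The *forbidden subspaces* of a configuration $B$ are:

- $\langle\delta_p\rangle$, for each cell $p$;
- the space of shifts of $a$, and the space of shifts of $b$, for each entry $(a,b)$;
- $U_c=\langle m_6(c),\dots,m_{11}(c)\rangle$, for each isolated central segment $c$.

**Definition 2.7.** A subset $S\subseteq L$ is a *cut* if the following conditions hold. Every row $c$, taken with its entry, is contained in $S$ or meets $S$ in one of two ways:

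- *linear type*: two or three consecutive cells, of rounds between 2 and 15;
- *end type*: the entry, the first $i$ cells and the last $k$ cells, with $0\le i,k\le3$.

The two cells of $c$ next to this part are its *boundary cells*. In the end type they have rounds $i+1$ and $16-k$. The other cells of $c\setminus S$ are *inner for $S$*, and they must be private. Finally, $S$ contains every element that belongs to no row, except possibly the pinned cell.

A cut is closed, and $L$ is one of its completions. The space $V(L/S)$ is spanned by the boundary moves and the moves of the deep variables of that completion.

**Proposition 2.8.** *Let $L$ be a generic closed completion of an admissible configuration $B$ without attached entries. If a cut $S$ does not contain $B$, then the restriction of $V(L/S)$ to $B$ contains a forbidden subspace.*

*Proof.* Assume that it contains none. Let $c$ be a row not contained in $S$. We first show that $B$ contains no cell of $c$ that is inner for $S$, and that $B$ does not contain the entry of $c$ if $c$ has linear type.

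*Linear type.* Suppose that $c$ comes from an entry seed of $B$. By symmetry we may assume that $c\cap S$ lies in rounds at most 9. Then cells $11,\dots,16$ are inner for $S$. If the right stub in $B$ occupies rounds $u,\dots,16$, then $u\ge13$ and $m_{u-1}$ restricts to $\delta_{p_u}$. If this stub is empty, $\langle m_{16},m_{17}\rangle$ restricts to the shifts of $b$. Both are excluded.

So $c$ comes from a linear seed, of rounds $u,\dots,v$, and its entry is not in $B$. If the seed has a cell inner for $S$ to the right of $c\cap S$, then $m_{v+1}\in V(L/S)$ restricts to $\delta_{p_v}$. The left side is symmetric.

*End type.* Cells $5,\dots,12$ are inner for $S$. Suppose that a cell inner for $S$ lies in $B$. Let $u,\dots,v$ be the rounds of the maximal run of cells of $c\cap B$ containing it.

If $u\le5$ and $v\ge12$, the run contains a central segment. This segment is isolated, because its cells are private and every central segment lies in a row. The moves $m_6,\dots,m_{11}$ then give a forbidden subspace.

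Otherwise we may assume by symmetry that $v\le11$. Cells $v$ and $v+1$ are inner for $S$. Cell $v+2$ is outside $S$, since $v+2\le13$. It is private, since it is an inner cell of the completion of $B$. Hence $m_{v+1}$ belongs to $V(L/S)$ and restricts to $\delta_{p_v}$, which is excluded.

It remains to consider a cell $p\notin S$ that is a boundary cell for $S$ or is pinned. Apart from $y_p$, its boundary move changes only cells inner for $S$ and entries of rows of linear type. We have seen that these are outside $B$. If $p$ were in $B$, the move would restrict to $\delta_p$. Thus $B\subseteq S$. ∎

## 2.4 Recovering a configuration from its completion

We describe two procedures. They see how the cells and entries of $L$ are arranged in rows, and they may *test* subspaces of $V(L)$. Here $L$ is a generic closed completion of an unknown configuration $B$, and we assume:

> **(T)** A test $U$ passes if $U\subseteq V(L/B)$. It fails if the restriction of $U$ to $B$ contains a forbidden subspace.

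**The procedure Peel.** Start with the set $S$ of all cells. For $p\in S$, let $U_p$ consist of the moves of $V(L)$ whose restriction to $S$ lies in $\langle\delta_p\rangle$. Remove from $S$ every $p$ for which $U_p|_S\ne0$ and the test $U_p$ passes. Repeat until nothing changes. The variant $\mathrm{Peel}_\alpha$ never tests or removes the pinned cell.

**Lemma 2.9.** *If $B$ is a table, Peel outputs $B$. So does $\mathrm{Peel}_\alpha$ if $B$ contains the pinned cell. Only the forbidden subspaces $\langle\delta_p\rangle$ are used, and $\mathrm{Peel}_\alpha$ uses them only for unpinned $p$.*

*Proof.* By (T), no cell of $B$ is removed, and every $p\in S\setminus B$ with $U_p|_S\neq0$ is removed. If $S$ contains an inner cell, take the outermost one on its side of its row. The move of the next variable restricts to its $\delta_p$. If $S\setminus B$ contains only boundary cells, the boundary moves have this property. So the procedure continues until $S=B$. ∎

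**The procedure Core.** Let $p$ be the cell of round $j\le8$ of a row $c$. The *side test* is $\langle m_{j+2},m_{j+3},m_{j+4}\rangle$. It is declared to fail if one of the cells $j+1,\dots,j+5$ is not private. Put
$$\mathrm{keep}(c,p)=\begin{cases}\text{cells } j+1,j+2,j+3&\text{if the side test fails},\\ \text{cells } j-3,j-2,j-1&\text{if it passes and } j\ge5,\\ \text{cells }1,\dots,j-1,14,15,16\text{ and the entry}&\text{if it passes and } j\le4.\end{cases}$$
For $j\ge9$, use the mirror image.

For each cell $p_0$, form the smallest set $X\ni p_0$ with the following property: if $p\in X$ is $p_0$ or a cell that is not private, then $c\setminus\mathrm{keep}(c,p)\subseteq X$ for every row $c$ through $p$. Call such cells $p$ *active*. If $S=L\setminus X$ is a cut, test $V(L/S)$. The output is the set of cells that lie in all the cuts that pass.

The variant $\mathrm{Core}_\alpha$ tests only cuts that contain the pinned cell. It also outputs entries. For each row, it tests $\langle m_{16},m_{17}\rangle$ if cells 15 and 16 are private and were not output. It tests $\langle m_0,m_1\rangle$ under the symmetric condition. It outputs every entry except those for which one of these tests passes.

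**Proposition 2.10.** *Let $B$ and $L$ be as in Proposition 2.8, with $Q\subseteq\{\alpha\}$. Then Core outputs the cells of the smallest closed subset of $L$ containing $B$. If $L$ has a pinned cell, $\mathrm{Core}_\alpha$ outputs the smallest closed subset containing $B$ and that cell.*

*Proof.* Let $A$ be the subset in question. A cut that passes contains $B$, by (T) and Proposition 2.8. It is closed, so it contains $A$.

As in Lemma 2.5, $L$ is a completion of $A$. The linear seeds of $A$ have at most three cells. Adding to $A$ the entries of the completed linear seeds that touch round 1 or 16 therefore gives a cut $A'$.

Let $p$ be a boundary cell of a row $c$ for $A'$, of round $j\le8$. We claim that $\mathrm{keep}(c,p)\supseteq c\cap A'$. If cells $j+1,\dots,j+5$ are inner for $A'$, the side test lies in $V(L/B)$. It passes, and the claim follows. Otherwise $c\cap A'$ consists of the cells $j+1,\dots,e$, with $e=j+2$ or $j+3$. If the side test is performed, cell $e$ is private. Every cell of $A\setminus B$ is pinned or lies in a row contained in $A$, so cell $e$ belongs to $B$. The move $m_{e+1}$ restricts to $\delta_{p_e}$, and the test fails. This proves the claim, and the case $j\geq 9$ is symmetric.

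Now let $p_0\notin A'$ be a boundary cell or the pinned cell. By the claim and induction, $X$ avoids $A'$, and each active cell is a boundary cell for $A'$ of every row through it. A row meeting $X$ thus has one or two active cells. With one, it meets $L\setminus X$ in $\mathrm{keep}(c,p)$. With two, it meets $L\setminus X$ in the intersection of the two sets $\mathrm{keep}$, which is $c\cap A'$. Its inactive cells in $X$ are private. Hence $L\setminus X$ is a cut containing $B$, and it passes. As $p_0$ varies, these sets $X$ cover all the cells outside $A$.

Finally, consider the entry of a row not contained in $A$. If the row comes from a linear seed of $A$, one of the two last tests is performed and lies in $V(L/B)$. If it comes from an entry seed, the entry belongs to $B$. Each of the two tests, when performed, then restricts to a forbidden subspace. ∎

# Chapter 3. A framework for coherent extensions

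In this chapter, tests become quantum measurements. They almost commute with one another and with random completions, which allows us to apply the classical statements above.

## 3.1 Probes

We take $M$ slots for each round and $M$ slots for entries. An *array* fills some of these slots, and repetitions are allowed. A configuration is identified with the uniform superposition of the arrays representing it. All our vectors and operations are invariant under permutations of the slots of each kind.

Once its occupied slots and keys are fixed, an array is a point of some $G^d$. We use two projective measurements:

- an *equation* asks whether a sum of coordinates equals a given constant;
- the *test* of a subspace $U\subseteq\mathbb F_2^d$ passes on the range of $\Pi_U$, the average of the translations by $U\otimes G$.

Equations commute with one another, and so do tests. An equation that is constant along $U$ commutes with $\Pi_U$. For any other equation, with projector $\Pi$,
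$$\|\Pi\,\Pi_U\|=N^{-1/2}.\tag{1}$$

**Definition 3.1.** A *probe* $T$ is an adaptive procedure that makes $M^{O(1)}$ such measurements and produces an output. It may depend on the occupied slots, the keys and other control registers. The involution $X_T$ runs $T$ coherently, adds its output to a target register, and undoes the run. Let $\mathrm{Mk}_T$ be the contraction that applies $X_T$ to a blank target and projects the workspace onto its blank state. We say that $T$ *reads* a register in a vector if its output equals the content of that register w.h.p.

The procedures of Section 2.4 are probes. They begin by measuring the equations that determine the rows, their entries and the pinned cell. They stop, and output all occupied slots, if the array is not a closed configuration.

**Lemma 3.2.**

1. *The coherent runs of two probes commute up to $\approx$.*
2. *$X_T$ restores its workspace up to $\approx$. In particular, $\mathrm{Mk}_T$ preserves norms up to $\approx$.*
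3. *If $T$ reads a register in $Y$, then $Y\approx\mathrm{Mk}_T\mathrm{Mk}_T^\dagger Y$.*
4. *If $\mathrm{Mk}_T\Phi\approx\mathrm{Mk}_{T'}\Phi'$, then $\Phi\approx\Phi'$.*

*Proof.* By (1), exchanging two controlled measurements from different runs costs $O(N^{-1/2})$. This proves the first statement.

It follows that two runs of $T$ have the same outcomes w.h.p., because each measurement can be moved next to its repetition. So run a second copy of $T$ beforehand, and take the output from this copy. The run inside $X_T$ then cancels with its inverse. The second run is an isometry that almost commutes with $X_T$, which proves the second statement.

For the third, $X_TY$ has a blank target up to $\approx$, and we apply $X_T$ again.

For the fourth, $X_TX_{T'}$ agrees up to $\approx$ with $X_{T''}$, where $T''$ outputs the sum of the two outputs. Thus $X_{T''}(\Phi'\otimes|0\rangle)\approx\Phi\otimes|0\rangle$. So $T''$ outputs 0 w.h.p. on $\Phi'$, and $X_{T''}$ almost fixes $\Phi'\otimes|0\rangle$. ∎

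## 3.2 Rules

**Definition 3.3.** A *rule* $\rho$ evaluates $M^{O(1)}$ equations on an array $z$. From the outcomes, and from a uniform choice of new slots, it selects an affine space $\mathcal V$ of larger arrays, defined by equations. It outputs a uniform point $z'$ in the fibre of $\mathcal V$ over $z$. The set of old slots is the *mark*. We require that $\mathcal V$ can be recovered w.h.p. from the mark and equations on $z'$. The associated isometry is
$$E_\rho|z\rangle=\sum_{z'}\sqrt{\Pr[z']}\;|z'\rangle|\text{mark}\rangle .$$

The completions and the partial steps of Lemma 2.5 are rules. On an array where they are undefined, or where slots are lacking, they add nothing. For a closed completion $L$ of $B$, the direction of $\mathcal V$ is $V(L)$ and that of the fibres is $V(L/B)$. A composite of polynomially many rules is a rule up to $\approx$: declare false every equation that depends on the newly sampled values.

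**Lemma 3.4.** *Let $\rho$ be a rule.*

1. *For every probe $T$ there is a probe $T^\uparrow$, controlled by the mark, with $\mathrm{Mk}_{T^\uparrow}E_\rho\approx E_\rho\mathrm{Mk}_T$.*
2. *For every probe $T$ on the larger arrays whose output is a set of old slots or a bit, there is a probe $T^\downarrow$ with $\mathrm{Mk}_TE_\rho\approx E_\rho\mathrm{Mk}_{T^\downarrow}$.*
3. *Let $\mathcal F$ be a family of $M^{O(1)}$ subspaces, selected by equations, whose tests all fail w.h.p. on $\Psi$. In any probe run on $E_\rho\Psi$, w.h.p. every test along the fibres passes, and every test whose restriction to the old slots contains a member of $\mathcal F$ fails.*

*Proof.* We may keep in an auxiliary register the outcomes of the equations of $\rho$ and the space $\mathcal V$, since they can be recomputed. Then $E_\rho$ consists of a run of equations, the choice of slots, and the uniform extension along the fibres. The run almost commutes with every probe. It remains to compare measurements before and after the uniform extension, for a fixed $\mathcal V$.

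An equation that is constant on the fibres corresponds exactly to an equation on the old coordinates. Any other equation holds with amplitude at most $N^{-1/2}$. A test contained in the direction of $\mathcal V$ corresponds exactly to the test of its restriction. Any other test breaks an equation of $\mathcal V$, so it passes with amplitude at most $N^{-1/2}$, by (1).

These substitutions define $T^\downarrow$. It does not depend on the choice of new slots, by symmetry. To define $T^\uparrow$, replace each test by its preimage in the direction of $\mathcal V$. If the test is not contained in the projection of that direction, declare that it fails, which is again justified by (1).

For the last statement, make the same substitutions, and let the tests of $\mathcal F$ act first. A test along the fibres becomes the test of the zero space. If $U\supseteq F$, then $\Pi_U(1-\Pi_F)=0$. We conclude by Lemma 3.2. ∎

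**Definition 3.5.** We write $\Psi\xrightarrow{\rho}\Phi$ if $E_\rho\Psi\approx\mathrm{Mk}_T\Phi$ for some probe $T$.

Thus $\Phi$ is the extension of $\Psi$ with its mark erased. We say that $\rho$ *factors* as $\rho_1$ followed by $\rho_2$ if two conditions hold on the inputs considered. The two laws are within $M^{O(1)}/N$, and the second mark can be recovered by equations from the output and the first mark. Lemma 2.5 provides all the factorisations that we need.

**Proposition 3.6.** *If $\Psi\xrightarrow{\rho}\Phi$, then $\Psi$ and $\rho$ determine $\Phi$ up to $\approx$. Suppose moreover that $\rho$ factors as $\rho_1$ followed by $\rho_2$.*

1. *If $\Psi\xrightarrow{\rho_1}\Phi$, then $\Phi\xrightarrow{\rho_2}\Theta$ holds if and only if $\Psi\xrightarrow{\rho}\Theta$ holds.*
2. *If $\Psi\xrightarrow{\rho}\Theta$, there is a vector $\Phi$ with $\Psi\xrightarrow{\rho_1}\Phi\xrightarrow{\rho_2}\Theta$. It is obtained from $\Psi$ by a linear contraction that depends only on the rules and the given probe.*

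*Proof.* Uniqueness is Lemma 3.2(4). Laws at total variation distance $\varepsilon$ have square-root vectors at distance at most $\sqrt{2\varepsilon}$. So, up to $\approx$, the vector $Y=E_{\rho_2}E_{\rho_1}\Psi$ is $E_\rho\Psi$ with the second mark computed.

If $\Psi\xrightarrow{\rho_1}\Phi$ through $T$, Lemma 3.4 gives
$$Y\approx\mathrm{Mk}_{T^\uparrow}E_{\rho_2}\Phi.\tag{2}$$
Under either hypothesis of the first statement, $Y$ is therefore obtained from $\Theta$ by probes that write both marks. Erasing the second mark gives $\Psi\xrightarrow{\rho}\Theta$. Cancelling the first mark in (2), by Lemma 3.2(4), gives $\Phi\xrightarrow{\rho_2}\Theta$.

For the second statement, the given probe $T$ reads the first mark in $Y$. Hence $T^\downarrow$ reads it in $E_{\rho_1}\Psi$, and we take $\Phi=\mathrm{Mk}_{T^\downarrow}^\dagger E_{\rho_1}\Psi$. ∎

**Lemma 3.7.** *Let $X$ be a set of addresses, given by constants or by sums of coordinates of other elements, and selected by equations on those elements. Suppose that the tests $\langle\delta_p\rangle$ of the cells with address in $X$ fail w.h.p. on $\Psi$. Then*
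$$\Psi\longrightarrow\Big(\prod_{\alpha\in X}C_\alpha\Big)\Psi$$
*for the rule that adds the missing cells with uniform values. The same holds for entries, with the operators $C_a$ and the shifts of $b$.*

*Proof.* On the part of $\Psi$ where these tests fail, the product fixes the cells that are present and adds a uniform cell at each missing address. The new cells are exactly those whose test passes. For entries, the injectivity condition changes each $C_a$ by $O(\sqrt M/N)$. ∎

# Chapter 4. The simulator and proof of the main theorem

We attach to each state of the real oracle a state of the ideal experiment, and we show that this correspondence respects queries. The vectors involved form the following diagram, where $\psi$ is real and $\varphi$ is ideal:
$$\psi\xrightarrow{\ \mathrm{Cl}^*\ }\Phi\xleftarrow{\ \mathrm{Cl}^*\ }\varphi\xleftarrow{\ \mathrm{Cl}\ }\chi .$$
Each of them is the image of $\psi$ under a fixed linear contraction that acts only on the oracle registers.

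## 4.1 Reduced states

A vector is *reduced* if, w.h.p., it is an admissible configuration without attached entries and the tests of all its forbidden subspaces fail. By Lemma 3.4(3), hypothesis (T) holds w.h.p. on every closed completion of a reduced vector.

**Proposition 4.1.** *Let $\psi$ be harmonic and supported on tables of at most $t$ cells. There are a vector $\Phi$ and a reduced vector $\chi$, supported on arrays with $O(t)$ elements, such that $\psi\xrightarrow{\mathrm{Cl}^*}\Phi$ and $\chi\xrightarrow{\mathrm{Cl}^*}\Phi$.*

*Proof.* The tests $\langle\delta_p\rangle$ fail on $\psi$. By Lemmas 3.4(3) and 2.9, Peel reads the mark in $E_{\mathrm{Cl}^*}\psi$. This gives $\Phi$.

*Construction of $\chi$.* Let $T$ be the probe that finds the isolated central segments, tests each $U_c$, and flags those that pass. Put $F=\mathrm{Mk}_T\psi$. Up to $\approx$, this vector is uniform in the variables $x_6,\dots,x_{11}$ of each flagged segment. Call $(x_4,x_5,x_{12},x_{13})$ the *link* of the segment. Let Fill be the isometry that replaces each link by a flagged central segment with uniform $x_6,\dots,x_{11}$. Then $F\approx\mathrm{Fill}\,\psi_1$, where $\psi_1=\mathrm{Fill}^\dagger F$.

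The *outer* rounds $1,\dots,4$ and $13,\dots,16$ have not been touched, so $\psi_1$ is harmonic in them. Apply $C_\alpha$ at all outer addresses, which makes the outer tables total. Convert each link into an entry, by evaluating these tables backwards from $(x_4,x_5)$ and forwards from $(x_{12},x_{13})$. Then apply all these $C_\alpha$ again, and call the result $\chi$. The conversion is unitary and uses eight queries per link. Hence $\chi$ has $O(t)$ elements.

*The forbidden tests.* The vector $\chi$ is harmonic in the outer rounds. The tests $\langle\delta_p\rangle$ of the other cells are the same as on $F$, where they fail. The isolated central segments of $\chi$ are the unflagged isolated central segments of $F$, whose tests fail.

For fixed outer tables, the conversion is a bijection from $(x_4,x_5)$ to $a$. It therefore turns the average over $(x_4,x_5)$ into the average over $a$. Fill turns the shift of $x_4$ into $\delta_p$ for a cell $p$ of round 5, whose test fails on $F$. So the test of the shifts of $a$ fails on $\chi$. The same holds for $b$.

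*The two arrows.* Apply the operators $C_\alpha$, round by round, along the outer paths that start from the links of $\psi_1$. Do the same along the outer paths that start from the entries of $\chi$, and call the result $\chi'$. In both cases the cells on the paths end in the standard basis and all other cells remain compressed. A path can be followed from either end, so the two results agree once each link is replaced by its entry.

In $\chi'$ every stub has exactly four cells w.h.p., because the next addresses are those of deleted cells. By Lemma 3.7, each of the eight steps from $\chi$ to $\chi'$ is an arrow. An extension cannot shorten a stub, so $\chi$ is admissible and has no attached entry w.h.p. Thus $\chi$ is reduced.

Now apply the eight outward steps to $F$, attach an entry to each flagged row, and erase the flags, which these entries determine. Call the result $\Theta$. By the agreement just noted, $\chi'\to\Theta$ for the completion along all entry seeds.

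By Lemma 3.4(1), $F\xrightarrow{\mathrm{Cl}^*}\mathrm{Mk}_{T'}\Phi$, where $T'$ runs Peel and then outputs the flags of $T^\uparrow$. The rule $\mathrm{Cl}^*$ factors through each step from $F$ to $\Theta$. We apply Proposition 3.6(1) along these steps, with the flags as a control register, and then erase the flags. This gives $\Theta\xrightarrow{\mathrm{Cl}^*}\Phi$. The rule also factors through each step from $\chi$ to $\Theta$, and the same proposition gives $\chi\xrightarrow{\mathrm{Cl}^*}\Phi$. ∎

A configuration with $O(t)$ elements has $O(t^2)$ seeds. So $M$ slots of each kind suffice for all the completions that we use.

The rule $\mathrm{Cl}^*$ factors through $\mathrm{Cl}$. Proposition 3.6(2) then gives a vector $\varphi=W\psi$ such that
$$\chi\xrightarrow{\mathrm{Cl}}\varphi\xrightarrow{\mathrm{Cl}^*}\Phi .$$
The map $W$ is linear, fixes the empty table, and satisfies $\|W\psi\|\approx\|\psi\|$. Up to $\approx$, its values are supported on closed configurations.

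## 4.2 The simulator

The simulator stores a closed configuration $K$, initially empty, all of whose entries are attached.

**Definition 4.2.** For an address $\alpha$, the circuit $R_\alpha$ performs three steps.

1. *Loading.* Grow the set $\sigma$ of triggered seeds as in $\mathrm{Cl}_\alpha$. For all linear seeds of $\sigma$ that touch round 1, call $P$ at their ends, in one batch, and store the entries. These seeds become entry seeds. Do the same with $P^{-1}$ at round 16. Repeat until nothing changes.
2. *Completion.* Generate in superposition the completion along $\sigma$ and $\alpha$, with one change. For a linear seed lying in rounds at most 9, obtain $(x_{16},x_{17})$ by calling $P$ at $(x_0,x_1)$. For any other linear seed, obtain $(x_0,x_1)$ by calling $P^{-1}$. Keep the result and the set of old cells, and uncompute everything else from them.
3. *Erasure.* Pass to the uniform superposition of arrays. Apply $X_{\mathrm{Core}}$ to the register holding the set of old cells. Return to the configuration.

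The side tests involve no entry and are performed directly. To test a cut $S$, take the circuit of Step 2 that generates the missing elements from $S$, in their given slots. Run it backwards, record whether these slots and its workspace are blank, and run it forwards.

The simulator answers a query by $R_\alpha^\dagger O_\alpha R_\alpha$, controlled by $\alpha$.

We fix any reversible implementation with $M$ slots of each kind. Its behaviour after an overflow or a collision will not matter. The workspace is kept from one query to the next, so each query is exactly an involution. A call to $P$ is disabled by putting its answer register in the uniform superposition, which both the true and the compressed cipher fix.

Step 1 has $O(M)$ batches of at most $M$ calls. Step 3 tests $O(M)$ cuts, with $O(M)$ calls each. So $q$ queries need $O(qM^2)=O(q^5)$ calls and polynomial time.

For the analysis, replace $P$ by the compressed cipher. A pair $(K,I)$ in which $I$ contains the entries of $K$ is identified with the configuration $K\cup I$. The unattached entries are hidden from the simulator, and Core does not use them.

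**Proposition 4.3.** *For every $\alpha$ there is a linear contraction $W_\alpha$, commuting with $O_\alpha$, such that for every $\psi$ as in Proposition 4.1,*
$$R_\alpha W\psi\approx W_\alpha C_\alpha\psi .$$

*Proof.* In $C_\alpha\psi$ the cell at $\alpha$ is present, and the tests $\langle\delta_p\rangle$ of the other cells fail. So $\mathrm{Peel}_\alpha$ gives an arrow $C_\alpha\psi\xrightarrow{\mathrm{Cl}^*_\alpha}\Phi^+$. Lemma 3.7 gives $\psi\to C_\alpha\psi$. By Proposition 3.6(1), we obtain successively
$$\psi\to\Phi^+,\qquad\Phi\to\Phi^+,\qquad\chi\to\Phi^+,$$
all for the rule $\mathrm{Cl}^*_\alpha$. By Proposition 3.6(2), there is a vector $\varphi^+$ with
$$\chi\xrightarrow{\mathrm{Cl}_\alpha}\varphi^+\xrightarrow{\mathrm{Cl}^*_\alpha}\Phi^+ .$$
We show that both sides of the statement are close to $\varphi^+$.

*The right side.* Since $\chi$ is reduced, Proposition 2.10 shows that $\mathrm{Core}_\alpha$ reads the second mark in $E_{\mathrm{Cl}^*_\alpha}E_{\mathrm{Cl}_\alpha}\chi$. By (2) and Lemma 3.2, it also reads the mark in $E_{\mathrm{Cl}^*_\alpha}\varphi^+$. Hence $\varphi^+\approx W_\alpha C_\alpha\psi$, where
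$$W_\alpha=E_{\mathrm{Cl}^*_\alpha}^\dagger\,\mathrm{Mk}_{\mathrm{Core}_\alpha}\,\mathrm{Mk}^\dagger_{\mathrm{Peel}_\alpha}\,E_{\mathrm{Cl}^*_\alpha},$$
restricted on both sides to configurations containing the address $\alpha$. No factor changes or removes the pinned cell. So $W_\alpha$ commutes with $O_\alpha$.

*Loading.* Once the output $b$ of a call is held in a register, the last operator $C_a$ of that call changes the state by $O(1/N)$. A batch therefore acts, up to $\approx$, as $\prod C_a$ followed by a copy of the entries, provided that these entries are present after $\prod C_a$.

Let $\rho_k$ be the rule that applies $\mathrm{Cl}$ and then the first $k$ batches, each of which adds the missing entries with a uniform other end. By Lemma 2.5, $\mathrm{Cl}_\alpha$ factors through $\rho_k$. Proposition 3.6 gives vectors with $\chi\xrightarrow{\rho_k}\varphi_k\to\varphi^+$, with $\varphi_k\to\varphi_{k+1}$, and with $\varphi_0\approx\varphi$. Each $\varphi_k$ is defined directly from $\chi$, so these errors are bounded uniformly in $k$.

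Consider an entry already present at an input of batch $k+1$. It is unattached and was not loaded earlier, so it comes from $\chi$. By Lemma 3.4(3), the test of the shifts of its other end fails w.h.p. Lemma 3.7 and uniqueness now show that the batch sends $\varphi_k$ to $\varphi_{k+1}$, up to $\approx$ and to the copied entries. The batches are unitary, so their errors add. Let $\varphi'$ be the last of these vectors. On it, the simulator has found exactly the seeds chosen by $\mathrm{Cl}_\alpha$, because an entry seed can only be triggered through one of its stubs, which the simulator sees.

*Completion.* The input of each call in Step 2 contains a newly sampled uniform variable. As in Lemma 2.4, w.h.p. these inputs are distinct and absent from $I$. Each call then creates an entry with a uniform other end. So Step 2 produces $E_{\mathrm{Cl}_\alpha}\varphi'$ up to $\approx$. Its mark is stored as the set of old cells, from which the old entries are determined by equations.

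*Erasure.* Let Gen be the isometry that generates the array from a cut $S$. By the same estimate, Gen is close to the uniform extension along $V(L/S)$, with the new entries added to $I$. Compressed queries are involutions, so the simulator measures exactly $\mathrm{Gen}\,\mathrm{Gen}^\dagger$. Up to $\approx$, this is the test $V(L/S)$. Hence Step 3 implements $X_{\mathrm{Core}}$.

By Proposition 2.10, Core reads the set of old cells when the mark of $\chi$ is present. By (2), it also reads this set in $E_{\mathrm{Cl}_\alpha}\varphi'$. Since $\varphi'\to\varphi^+$, Lemma 3.2 shows that Step 3 leaves $\varphi^+$ and a blank workspace. ∎

## 4.3 Proof of the main theorem

**Corollary 4.4.** *Let an algorithm make at most $t$ queries to the simulator and none to the cipher. Let $\psi$ be its state with the oracle of Theorem 1.1. Its state with the simulator and the compressed cipher is $\approx W\psi$.*

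*Proof.* Let $\psi'=C_\alpha O_\alpha C_\alpha\psi$. Applying Proposition 4.3 to $\psi'$ and to $\psi$ gives
$$R_\alpha W\psi'\approx W_\alpha O_\alpha C_\alpha\psi=O_\alpha W_\alpha C_\alpha\psi\approx O_\alpha R_\alpha W\psi .$$
So $W\psi'\approx R_\alpha^\dagger O_\alpha R_\alpha W\psi$. This is an operator bound that is uniform in $\alpha$, so it holds for superpositions of addresses. The operations of the algorithm commute with $W$, and the errors add over the queries. ∎

**Lemma 4.5.** *Let an algorithm as in Corollary 4.4 use its last 16 queries to evaluate the network, in either direction, keeping all intermediate values. Let $(\kappa,a,b)$ be the key and the two ends. With a true ideal cipher, $P_\kappa(a)=b$ w.h.p.*

*Proof.* In the real experiment, the 16 values agree with the total table. The operator $C_\alpha$ moves a cell of definite value by $O(N^{-1/2})$. So the compressed table $\psi$ contains the row w.h.p., and $E_{\mathrm{Cl}^*}\psi$ contains the entry $(\kappa,a,b)$.

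For fixed values of the algorithm's registers, this event is decided by equations. By Lemma 3.2 it holds w.h.p. in $\Phi$, and then in $E_{\mathrm{Cl}^*}\varphi$. An entry added to a closed configuration has a newly sampled uniform coordinate, so w.h.p. it differs from $(\kappa,a,b)$. Hence this entry is already present in $\varphi=W\psi$.

By Corollary 4.4, one more query to the compressed cipher at $(\kappa,a)$ returns $b$ w.h.p. Theorem 1.2 transfers this conclusion to $P$. ∎

*Proof of Theorem 1.3.* Let $\mathcal G_i$ be the ideal experiment with the following change to each of the first $i$ cipher queries of $\mathcal D$. The network is evaluated through the simulator, the result is added to the answer register, and the evaluation is undone. Each replacement uses 32 queries to the simulator. The experiment $\mathcal G_0$ is the ideal one.

In $\mathcal G_{i-1}$, we may insert the evaluation and its inverse around the $i$-th cipher query without changing anything, because simulator queries are involutions. Then $\mathcal G_{i-1}$ and $\mathcal G_i$ differ only on the component where the evaluation disagrees with $P$. No direct cipher query precedes this point. By Lemma 4.5, the squared norm of that component is at most $M^{O(1)}/N$ on average over $P$. So the acceptance probabilities in $\mathcal G_{i-1}$ and $\mathcal G_i$ differ by at most $M^{O(1)}N^{-1/2}$.

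In $\mathcal G_q$, the distinguisher has become an algorithm that makes at most $t$ queries to the simulator alone. With $H$ in place of the simulator, this algorithm is exactly the real experiment. Replace $P$ by the compressed cipher, using Theorem 1.2, and apply Corollary 4.4. The accepting projector $\Pi$ acts only on the registers of the algorithm, so $\Pi\psi$ is harmonic and
$$\|\Pi W\psi\|=\|W\Pi\psi\|\approx\|\Pi\psi\|.$$
Summing the errors, and recalling that $M=O(q^2)$, gives the theorem. ∎

Together with the converse construction of [Zha21], this gives the following statement.

**Corollary 4.6.** *Random oracles and ideal ciphers can each be constructed from the other with quantum indifferentiability.*

## 4.4 Directions for future research

We have not tried to optimise the number of rounds or the exponent $C$.

**Question 4.7.** What is the smallest number of rounds for which the Feistel network is quantum indifferentiable, and what is the best dependence of the error on $q$?

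Our simulator uses $q$ only to fix the size of its memory.

**Question 4.8.** Is there a simulator that does not know $q$, and whose running time is polynomial in the number of queries that it receives?
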